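\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[bookmarks=false]{hyperref}

{\theoremstyle{definition}\newtheorem{definition}{Definition}
\newtheorem{remark}[definition]{Remark}}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\PSL}{\operatorname{PSL}}

\begin{document}

\begin{center}
{\boldmath\LARGE\bf Virtual W$^*$-freeness for Kleinian groups\vspace{0.5ex}\\
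and one-relator groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip

\begin{abstract}\noindent
We prove that a finitely generated non-elementary Kleinian group has a finite index subgroup with von Neumann algebra $L(\F_2)$ if and only if it is not a lattice, and that all non-elementary one-relator groups with torsion or with negative immersions have such a subgroup. Both results follow from a free product decomposition for the von Neumann algebras of virtually free-by-cyclic groups.
\end{abstract}

In \cite{HV95}, P.\ de la Harpe and D.\ Voiculescu asked whether the II$_1$ factors of Fuchsian groups are free group factors. Later, S.\ Popa and D.\ Shlyakhtenko \cite{PS20} called a group \emph{W$^*$-free} when its von Neumann algebra is a free group factor, and raised the general problem of finding the groups with this property. The Fuchsian case was settled by Shlyakhtenko in \cite{Sh26a}. Shortly afterwards, it was shown in \cite{OA26} that all free group factors are isomorphic, so that a group $G$ is W$^*$-free exactly when $L(G) \cong L(\F_2)$.

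Building on \cite{OA26}, Shlyakhtenko \cite{Sh26b} and \L.\ Grabowski and M.\ Wirth \cite{GW26} proved that maximal cyclic subgroups of free groups generate freely complemented subalgebras, and deduced W$^*$-freeness for many amalgams over $\Z$. All nonabelian limit groups are W$^*$-free by \cite{GW26}. In the opposite direction, an infinite finitely presented sofic group with vanishing first $L^2$-Betti number is never W$^*$-free, see \cite[Theorem A]{Sh26c}. The positive results for finitely presented groups rest on splittings over amenable subgroups. They do not apply, for instance, to the fundamental group of a compact hyperbolic $3$-manifold with nonempty totally geodesic boundary, since neither this group nor any of its finite index subgroups has such a splitting.

In this article, we solve the W$^*$-freeness problem \emph{up to finite index} for all finitely generated non-elementary Kleinian groups, and for all non-elementary one-relator groups with torsion or with negative immersions. We do not know whether the passage to a finite index subgroup can be avoided (see Remark \ref{rem}). The groups that we prove to be virtually W$^*$-free are virtually free-by-cyclic, by the work of D.\ Kielak and M.\ Linton \cite{KL24a,KL24b}. A finitely generated free-by-cyclic group is an HNN extension of a free group along a subgroup that is typically nonamenable. We show that in a high cyclic cover, the two edge groups become as independent as the periodic part of the monodromy allows. A theorem of A.\ Jaikin-Zapirain \cite{Ja24} and a cut-off argument for Dirichlet functions then give exponentially decaying $\ell^2$-cocycles with prescribed values on both edge groups. Integrating these cocycles as in \cite{GW26} removes the HNN relations, at the cost of finitely many extra free generators. We absorb the extra generators by the method of \cite{OA26}, using the calculation in \cite{Al13,PV14} that the derivative of a suitable long word is a sum of many free Haar unitaries.

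\vspace{4mm}

We identify the elements of a group $\Gamma$ with the canonical unitaries in $L(\Gamma)$, and $\ell^2(\Gamma)$ with $L^2(L(\Gamma))$. Isomorphisms and free products of von Neumann algebras always refer to the canonical traces. A group is \emph{free-by-cyclic} if it has the form $N \rtimes \Z$, where $N$ is a free group of arbitrary rank. We write $\rk$ for the rank of a free group.

\begin{theorem}\label{thm.main}
Let $G$ be a finitely generated group that has a finite index subgroup of the form $N \rtimes \Z$, with $N$ free of infinite rank. Then there exist a finite index subgroup $G_0 < G$, an integer $l \geq 0$ and subgroups $E_a = Z_a \rtimes \Z$ of $G_0$, $1 \leq a \leq l$, with every $Z_a$ nontrivial and free of finite rank, such that
$$L(G_0) \cong L(E_1) * \cdots * L(E_l) * L(\F_\infty) \; .$$
If $G$ has no subgroup of the form $\F_r \rtimes \Z$ with $2 \leq r < \infty$, one can choose $G_0$ such that $L(G_0) \cong L(\F_2)$.
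\end{theorem}

By a \emph{cocycle} on $\Gamma$, we mean a map $b : \Gamma \to \ell^2(\Gamma;\R)$ with $b(gh) = b(g) + \lambda_g b(h)$. When $\Gamma$ is finitely generated, with word length $|\,\cdot\,|$, we call $b$ \emph{decaying} if
$$\sum_{x \in \Gamma} (1+|x|)^2 \, b(g)(x)^2 < \infty \quad\text{for all}\;\; g \in \Gamma \; .$$
It is enough to check this for $g$ in a generating set. We use the following two results.

\begin{enumerate}[label=(\Alph*)]
\item\label{A} (Jaikin-Zapirain, \cite{Ja24}.) Let $F$ be free with basis $x_1,\ldots,x_n$ and let $H < F$ have basis $h_1,\ldots,h_r$. If no subgroup of $F$ containing $H$ has rank less than $r$, then $H$ is $L^2$-independent in $F$, i.e.\ the Fox matrix $(\partial h_i / \partial x_j)$ has rank $r$ over $L(F)$.

\item\label{B} (Grabowski and Wirth, \cite[Theorem 4.8, Corollaries 4.17 and 4.19]{GW26}.) Let $b$ be a decaying cocycle on a finitely generated group $\Gamma$ and let $\langle c \rangle \cong \Z$. There is a trace preserving automorphism $\theta$ of $L(\Gamma * \langle c \rangle)$ such that $\theta(c) = c$ and, for all $g \in \Gamma$,
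$$\|\theta(g) - g\| \leq 3\pi \|b(g)\|_2 \quad\text{and}\quad \|\theta(g) - cg\| \leq 3\pi \|b(g) - \delta_e\|_2 \; .$$
\end{enumerate}

Our first lemma produces the cocycles to which \ref{B} will be applied.

\begin{lemma}\label{lem.cocycle}
Let $F$ be a free group of finite rank and let $H < F$ have basis $h_1,\ldots,h_r$. Assume that every subgroup of $F$ strictly containing $H$ has rank larger than $r$. Then for every $i$, there is a decaying cocycle $b$ on $F$ with $b(h_i) = \delta_e$ and $b(h_j) = 0$ for all $j \neq i$.
\end{lemma}
\begin{proof}
Fix a basis $x_1,\ldots,x_n$ of $F$ and consider the Cayley tree with edges $(y,yx_j)$. A function $f : F \to \R$ is \emph{Dirichlet} if its gradient $df$ is square summable. The formulas
$$b(g)(x) = f(x^{-1}g) - f(x^{-1}) \quad\text{and}\quad f(g) = b(g)(e)$$
identify cocycles with Dirichlet functions modulo constants. So we are looking for a Dirichlet function $f$, with sufficient decay of $df$, such that
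\begin{equation}\label{eq.constraint}
f(yh_j) - f(y) = \delta_{j,i} \, \delta_{y,e} \quad\text{for all}\;\; y \in F \;\text{and}\; 1 \leq j \leq r \; .
\end{equation}
Denote by $\cA$ the set of bounded Dirichlet functions that are constant on every coset $yH$. It is an algebra, invariant under left translation and under composition with Lipschitz functions.

{\it Step 1. For every $g \in F \setminus H$, there is an $a \in \cA$ with $a(e) = 1$ and $a(g) = 0$.} The group $H_1 = \langle H,g \rangle$ has rank $r+1$, and all subgroups containing it have rank at least $r+1$. So \ref{A} applies to both $H$ and $H_1$. A cocycle can take arbitrary values on the $x_j$, and $b(h) = \sum_j (\partial h / \partial x_j) \, b(x_j)$. Hence the complex valued cocycles vanishing on $H$, resp.\ $H_1$, form Hilbert modules of dimension $n-r$, resp.\ $n-r-1$. Taking a real or an imaginary part, we find a cocycle that vanishes on $H$ and not at $g$. The corresponding function $f$ is constant on the cosets $yH$ and satisfies $f(yg) \neq f(y)$ for some $y$. Translate $f$ by $y$ and compose with a bounded Lipschitz function.

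{\it Step 2. Equation \eqref{eq.constraint} has a Dirichlet solution.} By M.\ Hall's theorem, $h_1,\ldots,h_r$ extends to a basis of a finite index subgroup $F_1 < F$. Let $u : F_1 \to \{0,1\}$ be the indicator function of the reduced words in this basis whose first letter is $h_i$. Extend $u$ to $F$ by $u(yz) = u(y)$, where $y \in F_1$ and $z$ runs through a right transversal containing $e$. Then $du$ has finite support and $u$ satisfies \eqref{eq.constraint} for all $y \in H$. Also, $u$ is constant on all cosets $yH$ except $H$ and finitely many others, say $g_1 H,\ldots,g_s H$. Multiplying the functions given by step~1, we get $a \in \cA$ with $a(e) = 1$ and $a(g_1) = \cdots = a(g_s) = 0$. Then $f = au$ is Dirichlet and satisfies \eqref{eq.constraint}.

{\it Step 3. The solution of least energy has an exponentially decaying gradient.} In terms of $\om = df$, equation \eqref{eq.constraint} prescribes the integrals of $\om$ along the paths $[y,yh_j]$, which we call \emph{arcs}. The square summable solutions form a nonempty closed affine space. Let $\om$ be its element of minimal norm and put $D = \max_j |h_j|$.

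A \emph{branch} at a vertex $v$ is the set $T$ of edges in a component of the complement of $v$. Let $T^+$ be the union of $T$ and the edges of the ball of radius $D$ around $v$. Every arc that has an edge in $T$ lies in $T^+$. Define $X_T \subset \ell^2(T^+)$ as the space of forms with integral zero along all these arcs, and $X_T^0 \subset X_T$ as the subspace of forms supported in $T$. Since $T^+ \setminus T$ is finite, $Y_T = X_T \ominus X_T^0$ is finite dimensional. Extended by zero, the elements of $X_T^0$ have integral zero along every arc, so that $\om$ is orthogonal to $X_T^0$. If $|v| \geq D$ and $T$ points away from $e$, the arc $[e,h_i]$ has no edge in $T$, and we get that $\om|_{T^+} \in Y_T$.

Up to translation, there are finitely many branches. Therefore, given $\eps > 0$, there is an integer $\rho$ such that for all $T$ and all $\eta \in Y_T$, the squared norm of $\eta$ outside the ball of radius $\rho$ around $v$ is at most $\eps \|\eta\|_2^2$. Write $I(m)$ for the squared norm of $\om$ outside the ball of radius $m$ around $e$. For $m \geq D$, we sum the above estimate over the branches $T$ at vertices of length $m$ that point away from $e$. An edge lies in at most $\kappa$ of the corresponding sets $T^+$, where $\kappa$ only depends on $n$ and $D$. We find that
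$$I(m+\rho) \leq \eps \kappa \, I(m-D) \quad\text{for all}\;\; m \geq D \; .$$
Taking $\eps = (2\kappa)^{-1}$, it follows that $I(m)$ decays exponentially. Since $b(x_j)(x)$ is the value of $\om$ on the edge $(x^{-1},x^{-1}x_j)$, the cocycle $b$ is decaying.
\end{proof}

The next lemma is a version of the absorption arguments of \cite{OA26,Sh26b,GW26}. We prove it in the form that we need. The words $w_m$, and the estimate for the sums $T_m$, are those of \cite{PV14}, where they are modeled on \cite{Al13}.

\begin{lemma}\label{lem.absorb}
Let $b$ be a decaying cocycle on a finitely generated group $\Gamma$. Assume that $x,y_1,y_2,\ldots \in \Gamma$ freely generate a free subgroup, that $b(x) = \delta_e$ and that $b(y_j) = 0$ for all $j$. Then $L(\Gamma) \cong L(\Gamma * \F_n)$ for all finite $n$.
\end{lemma}
\begin{proof}
It is enough to treat $n=1$. Write $M = L(\Gamma * \langle c \rangle)$ and fix a finite symmetric generating set $S \subset \Gamma$. We claim that for every $\eps > 0$, there are $w \in \Gamma$ and a trace preserving automorphism $\alpha$ of $M$ with
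\begin{equation}\label{eq.alpha}
\|\alpha(g) - g\| < \eps \quad\text{for all}\;\; g \in S \; , \quad\text{and}\quad \|\alpha(w) - c\| < \eps \; .
\end{equation}
Put $w_m = y_1 x \, y_2 x \cdots y_m x$. Then $b(w_m) = T_m$, where
$$T_m = p_1 + \cdots + p_m \quad\text{and}\quad p_j = y_1 x \cdots y_{j-1} x \, y_j \; .$$
The elements $y_1, xy_2, xy_3,\ldots$ are free, and so are their partial products $p_j$. By \cite[Example 5.5]{HL00}, the distribution of $m^{-1} T_m T_m^*$ converges to a law without atom at $0$. So the elements $\xi_m = T_m^* (T_m T_m^* + \sqrt{m})^{-1}$ satisfy
$$\|\xi_m\| \leq m^{-1/4} \quad\text{and}\quad \|1 - T_m \xi_m\|_2 = \bigl\| (1 + m^{-1/2} T_m T_m^*)^{-1} \bigr\|_2 \to 0 \; .$$
Take $m$ large and approximate the inverse in $\xi_m$, in norm, by a real polynomial in $T_m T_m^*$. We get $\xi \in \R\Gamma$ with $\|\xi\|$ and $\|1 - T_m \xi\|_2$ as small as we like. Then $g \mapsto b(g)\xi$ is a decaying cocycle that is small on $S$ and close to $\delta_e$ at $w = w_m$. By \ref{B}, there is an automorphism $\theta$ that moves the elements of $S$ by less than $\eps$ and satisfies $\|\theta(w) - cw\| < \eps$. Composing $\theta$ with the automorphism that fixes $\Gamma$ and maps $c$ to $cw^{-1}$, the claim follows.

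Let $z_1,z_2,\ldots \in M$ be a $\|\,\cdot\,\|_2$-dense sequence. Starting from $\beta_0 = \mathrm{id}$, we choose trace preserving automorphisms $\beta_j$ of $M$ and elements $a_j \in \C\Gamma$ such that
$$\|\beta_j(a_j) - z_j\|_2 < 2^{-j} \quad\text{and}\quad \|\beta_j(a) - \beta_{j-1}(a)\|_2 < 2^{-j} \;\;\text{for all}\;\; a \in S \cup \{a_1,\ldots,a_{j-1}\} \; .$$
Given $\beta_{j-1}$, take a $*$-polynomial $P$ with $\|P(S,c) - \beta_{j-1}^{-1}(z_j)\|_2 < 2^{-j-1}$. Then apply \eqref{eq.alpha}, with $\eps$ small enough in terms of $P$ and $a_1,\ldots,a_{j-1}$, and put $\beta_j = \beta_{j-1} \circ \alpha$ and $a_j = P(S,w)$. The restrictions of the $\beta_j$ to $\C\Gamma$ converge pointwise in $\|\,\cdot\,\|_2$. Their limit extends to a trace preserving embedding $\pi : L(\Gamma) \to M$. As $\|\pi(a_j) - z_j\|_2 \leq 2^{-j+1}$ for all $j$, the embedding $\pi$ is onto.
\end{proof}

We recall a few facts about free factors, all of which follow from the Kurosh subgroup theorem (cf.\ \cite[Section 2.6]{BFH00}). Let $N$ be a free group. A free factor of $N$ is malnormal, and it is a free factor of every subgroup containing it. Every finitely generated subgroup lies in a smallest free factor, which has finite rank. A \emph{factor system} of $N$ is a finite, possibly empty, set $\cA$ of conjugacy classes of nontrivial finitely generated subgroups that have representatives $A_1,\ldots,A_l$ such that $A_1 * \cdots * A_l$ is a free factor of $N$. An element is \emph{carried} by $\cA$ if it is conjugate into one of the $A_i$. The \emph{complexity} of $\cA$ is $\sum_i (2 \rk A_i - 1)$. If every member of $\cA$ is conjugate into a member of a factor system $\cA'$, then the complexity of $\cA$ is at most that of $\cA'$, with equality only if $\cA = \cA'$.

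When $K < N$ is finitely generated, the nontrivial groups $K \cap g A_i g^{-1}$, $g \in N$, form a factor system $K \wedge \cA$ of $K$. Its representatives can be chosen to include all nontrivial $K \cap A_i$. We define $K \wedge A$ in the same way when $A$ is a free factor of $N$ of any rank. Finally, the union of the $A_i \wedge \cA'$ is a factor system $\cA \wedge \cA'$ of $N$. It carries precisely the nontrivial elements that are carried by both $\cA$ and $\cA'$.

From now on and until the end of the proof of Theorem \ref{thm.main}, we fix a finitely generated group $G = N \rtimes \langle t \rangle$, with $N$ free of infinite rank, and we write $\psi(x) = txt^{-1}$ for $x \in N$. The following refinement of a theorem of M.\ Feighn and M.\ Handel is essentially contained in \cite{Li25b}.

\begin{lemma}\label{lem.hnn}
There is a finitely generated free factor $F = U * C$ of $N$, with $\rk U \geq 2$, $C \neq \{e\}$ and $\psi(U) \subset F$, such that $G$ is the HNN extension
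\begin{equation}\label{eq.hnn}
G = \langle F, t \mid t u t^{-1} = \psi(u) \;\text{for all}\; u \in U \rangle \; .
\end{equation}
\end{lemma}
\begin{proof}
By \cite[Proposition 2.3 and its proof]{FH99}, there is a finitely generated subgroup $F = U * C$ of $N$ such that $\psi(U) \subset F$ and \eqref{eq.hnn} holds. Then $N$ is the amalgam of the groups $\psi^j(F)$, $j \in \Z$, along the groups $\psi^j(U)$. Writing $C_j = \psi^j(C)$ and $P = \langle \psi^j(F) \mid j < 0 \rangle$, we have that $U \subset P$ and $N = P * C_0 * C_1 * \cdots$.

Let $V$ be the smallest free factor of $N$ containing $U$. It is a free factor of $P$. So $V * C_0$ is a free factor of $N$. It contains $\psi(U)$, and hence $\psi(V)$. If $C$ were trivial, a comparison of ranks would give $\psi(V) = V$ and then $N = V$, contrary to our assumption.

Put $U' = V * C_0 * C_1$ and $F' = U' * C_2$. Then $F'$ is a free factor of $N$ and $\psi(U') \subset F'$. Let $G'$ be the HNN extension of $F'$ along $\psi|_{U'}$, with its natural surjection onto $G$. The subgroup of $G'$ generated by the $t^j F' t^{-j}$, $j \geq 0$, is the free product of $U'$ and the $t^j C_2 t^{-j}$, $j \geq 0$. So it maps injectively to $G$. Its conjugates by the powers of $t$ exhaust the kernel of $G' \to \Z$. Hence $G' = G$, and we replace $(F,U,C)$ by $(F',U',C_2)$.
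\end{proof}

Fix $F = U * C$ as in Lemma \ref{lem.hnn} and put
$$U_j = \psi^j(U) \; , \quad C_j = \psi^j(C) \; , \quad P_j = \langle \psi^i(F) \mid i < j \rangle \; , \quad Q_j = \langle \psi^i(F) \mid i \geq j \rangle \; .$$
Then $N = P_j *_{U_j} Q_j$ and $Q_j = U_j * C_j * C_{j+1} * \cdots$. Since $U_j$ is a free factor of $P_j$, the groups $Q_j$ and $B_k = U * C_0 * \cdots * C_{k-1}$ are free factors of $N$. For $k \geq 1$, the index $k$ subgroup $G_k = N \rtimes \langle t^k \rangle$ is the HNN extension of $B_k$ along $\psi^k : U \to U_k$.

Define factor systems by $\cU_0 = \{[U]\}$ and $\cU_{j+1} = \cU_j \wedge \psi(\cU_j)$. Their complexities are nonincreasing, so that we can fix $m$ with $\cU_{m+1} = \cU_m$. Put $\cZ = \cU_m$. Every member of $\cZ$ is conjugate into a member of $\psi(\cZ)$, and both systems have the same complexity. So $\psi(\cZ) = \cZ$. By construction, we get for every $i \in \Z$ that
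\begin{equation}\label{eq.carried}
\text{$x \neq e$ is carried by $\cZ$ whenever $x$ is conjugate into each of $U_i,\ldots,U_{i+m}$.}
\end{equation}
Choose representatives $Z_1,\ldots,Z_l$ of $\cZ$ and elements $u_1,\ldots,u_q$ such that
$$U = Z_1 * \cdots * Z_l * \langle u_1 \rangle * \cdots * \langle u_q \rangle \; .$$
Fix $p \geq 1$ such that $\psi^p$ preserves every conjugacy class $[Z_a]$, and let $k$ be a positive multiple of $p$. Write $\psi^k(Z_a) = g_a Z_a g_a^{-1}$. By malnormality, $g_a \in B_k$. When $l = 0$, we put $g_1 = e$. Define
$$\vphi = \Ad g_1^{-1} \circ \psi^k : U \to B_k \quad\text{and}\quad h_a = g_1^{-1} g_a \; ,$$
so that $h_1 = e$ and $\vphi(Z_a) = h_a Z_a h_a^{-1}$. Let $\cB_k$ be the list consisting of a basis of $U$, the elements $h_2,\ldots,h_l$ and the elements $\vphi(u_1),\ldots,\vphi(u_q)$. Its length $r$ does not depend on $k$.

\begin{lemma}\label{lem.basis}
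Let $R \geq 1$ and let $k \geq 2R(m+1)$ be a multiple of $p$. If a subgroup $K < N$ of rank at most $R$ contains $\cB_k$, then $\cB_k$ is part of a basis of $K$.
\end{lemma}
\begin{proof}
The factor systems $K \wedge Q_j$ decrease with $j$ and have complexity between $0$ and $2R-1$. So we can fix $i$ with $0 \leq i \leq k-m$ such that $K \wedge Q_i = \cdots = K \wedge Q_{i+m}$. Denote by $\cT_j$ the Bass--Serre tree of $N = P_j *_{U_j} Q_j$. Its vertices are of type $P$ or of type $Q$. Since $U_j$ is malnormal in $N$, a nontrivial element of $N$ fixes at most one edge of $\cT_j$. We write $K_y$ for the stabilizer in $K$ of a vertex or edge $y$ of $\cT_i$. It is a free factor of $K$ when $y$ is an edge or a vertex of type $Q$.

{\it Every nontrivial edge stabilizer $K_f$ has the form $K \cap g Z_a g^{-1}$.} Let $x \in K_f$ be nontrivial and $i \leq j \leq i+m$. Then $x$ is conjugate into $P_i \subset P_j$. It is also conjugate into $Q_i$, and hence into $Q_j$ by the choice of $i$. So $x$ fixes a vertex of each type in $\cT_j$, and thus an edge. By \eqref{eq.carried}, $x$ is carried by $\cZ$. As this holds for all $x$, the system $K_f \wedge \cZ$ consists of $K_f$ alone, i.e.\ $K_f \subset g Z_a g^{-1}$ for some $g$ and $a$. The group $g Z_a g^{-1}$ is conjugate into $U_i$ and so fixes an edge of $\cT_i$. This edge can only be $f$, which proves the statement.

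Consider the vertices $v = P_i$ and $v' = g_1^{-1} Q_i$ of $\cT_i$. Since $0 \leq i \leq k$, the group $U$ fixes $v$ and the group $\vphi(U)$ fixes $v'$. So $\vphi(Z_a) = h_a Z_a h_a^{-1}$ fixes both $h_a v$ and $v'$. These two vertices must then be joined by an edge $f_a$, and $K_{f_a} = \vphi(Z_a)$. The edges $f_1,\ldots,f_l$ lie in different $K$-orbits, because their stabilizers are not conjugate. If $l = 0$, let $f_1$ be the base edge. In all cases, $f_1$ joins $v$ to $v'$.

Let $w$ be a vertex of type $Q$. The nontrivial stabilizers of the edges at $w$ are members of $K_w \wedge \cZ$, and different $K_w$-orbits of edges give different members. We can therefore choose representatives for the $K_w$-orbits of edges at $w$ in such a way that
\begin{equation}\label{eq.vertex}
K_w = (\text{free product of the stabilizers of the chosen edges}) * K'_w
\end{equation}
for some subgroup $K'_w$. For $w = v'$, we obtain \eqref{eq.vertex} by applying the Kurosh theorem to a decomposition
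$$N = \vphi(Z_1) * \cdots * \vphi(Z_l) * \vphi(\langle u_1,\ldots,u_q \rangle) * N' \; .$$
Since $\vphi(U) \subset K_{v'}$, we may then assume that the $f_a$ are among the chosen edges and that $\vphi(u_1),\ldots,\vphi(u_q)$ is part of a basis of $K'_{v'}$.

Form the graph of groups $K \backslash \cT_i$ using these choices, with $v$ and $v'$ among the representatives of the vertices. Its fundamental groupoid is generated by the vertex groups and the edges, with one relation for every basis element of every edge group. By \eqref{eq.vertex}, each relation expresses a different basis element of a vertex group of type $Q$ in terms of an edge and a vertex group of type $P$. We delete these generators and relations. The groupoid is thus freely generated by the edges, bases of the vertex groups of type $P$ and bases of the groups $K'_w$. Contracting a maximal tree that contains the image of $f_1$, we get a basis of $K$. It contains the chosen bases of $K_v$ and $K'_{v'}$, as well as the elements $h_2^{\pm 1},\ldots,h_l^{\pm 1}$ that correspond to $f_2,\ldots,f_l$. Since $U$ is a free factor of $K_v$, the lemma follows.
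\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Passing to a finite index subgroup, we may assume that $G = N \rtimes \langle t \rangle$ and use the notation above. Take a multiple $k$ of $2p$ with $k \geq 2(r+1)(m+1)$, and write $B = B_k$ and $\cB = \cB_k$. With the stable letter $s = g_1^{-1} t^k$, we have that
$$G_k = \langle B, s \mid s u s^{-1} = \vphi(u) \;\text{for all}\; u \in U \rangle \; .$$
We prove that $G_0 = G_k$ has the required properties.

{\it Step 1. Construction of cocycles.} By Lemma \ref{lem.basis} with $R = r+1$, the list $\cB$ is a basis of the subgroup $H$ that it generates. Note that $H$ contains $U$ and $\vphi(U)$. Since $\rk B \geq k > r$, we have that $H \neq B$. Subgroups of bounded rank in a free group satisfy the ascending chain condition. So we can take a subgroup $H' < B$ that is maximal among the subgroups of rank at most $r+1$ strictly containing $H$. By Lemma \ref{lem.basis}, $H'$ has a basis of the form $\cB \cup \{x_0\}$. By maximality, $H'$ satisfies the assumption of Lemma \ref{lem.cocycle}. For every $x \in \cB \cup \{x_0\}$, we thus find a decaying cocycle $b_x$ on $B$ that equals $\delta_e$ at $x$ and vanishes on the other members of this basis.

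{\it Step 2. We have $L(G_k) \cong L(G_k * \F_n)$ for all finite $n$.} View $\ell^2(B)$ as a subspace of $\ell^2(G_k)$. Since $b_{x_0}$ vanishes on $U$ and on $\vphi(U)$, it extends to a cocycle on $G_k$ that vanishes at $s$. The extension is decaying. Because $\rk U \geq 2$, we can choose an infinite free family $y_1,y_2,\ldots$ in $U$. It is free from $x_0$, so that Lemma \ref{lem.absorb} applies.

{\it Step 3. Changing the HNN relations.} Let $\widetilde{B}$ be the free product of $B$ and the free group on new letters $c_2,\ldots,c_l,d_1,\ldots,d_q$. Put $c_1 = e$. Apply \ref{B} to the cocycle $b_{h_a}$ and the letter $c_a$, for $2 \leq a \leq l$, and to the cocycle $b_{\vphi(u_j)}$ and the letter $d_j$, for $1 \leq j \leq q$. Extend each of the resulting automorphisms to $L(\widetilde{B})$ by fixing the other new letters. Their composition $\beta$ satisfies
$$\beta(u) = u \;\;\text{for all}\;\; u \in U \; , \quad \beta(h_a) = c_a h_a \quad\text{and}\quad \beta(\vphi(u_j)) = d_j \vphi(u_j) \; .$$
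Denote by $\vphi_a$ the automorphism $\Ad h_a^{-1} \circ \vphi$ of $Z_a$. Then $\beta \circ \vphi$ equals the injective group homomorphism $\vphi' : U \to \widetilde{B}$ given by
$$\vphi'(z) = c_a h_a \, \vphi_a(z) \, (c_a h_a)^{-1} \;\;\text{for}\;\; z \in Z_a \; , \quad \vphi'(u_j) = d_j \vphi(u_j) \; .$$
Let $\Lambda$ and $\Lambda'$ be the HNN extensions of $\widetilde{B}$ along $\vphi$ and $\vphi'$, both with stable letter $s$. We claim that $L(\Lambda) \cong L(\Lambda')$.

Indeed, the $*$-algebra generated by $L(\widetilde{B})$ and $s$ in $L(\Lambda)$ is spanned by $L(\widetilde{B})$ and the words
$$a_0 \, s^{\eps_1} a_1 \cdots s^{\eps_n} a_n \quad\text{with}\;\; n \geq 1 \; , \;\; \eps_j = \pm 1 \; , \;\; a_j \in L(\widetilde{B}) \; ,$$
in which $a_j \perp L(U)$ when $(\eps_j,\eps_{j+1}) = (1,-1)$, and $a_j \perp L(\vphi(U))$ when $(\eps_j,\eps_{j+1}) = (-1,1)$. By Britton's lemma, these words have trace zero. So all joint moments of $L(\widetilde{B})$ and $s$ are determined by the trace of $L(\widetilde{B})$ and the two embeddings of $L(U)$. The same holds in $L(\Lambda')$, and $\beta$ carries the first set of data to the second. Hence $\beta$ extends to an isomorphism $L(\Lambda) \to L(\Lambda')$ that maps $s$ to $s$.

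{\it Step 4. Identification of $\Lambda$ and $\Lambda'$.} The group $\Lambda$ is the free product of $G_k$ and a free group of finite rank. In the presentation of $\Lambda'$, the relations $s u_j s^{-1} = d_j \vphi(u_j)$ eliminate the letters $d_j$. If $l = 0$, it follows that $\Lambda' = B * \langle s \rangle$. If $l \geq 1$, replace the generators $s,c_2,\ldots,c_l$ by the elements $s_a = (c_a h_a)^{-1} s$, $1 \leq a \leq l$. The remaining relations become $s_a z s_a^{-1} = \vphi_a(z)$ for $z \in Z_a$. Since $Z_1 * \cdots * Z_l$ is a free factor of $B$, we get in both cases that
$$\Lambda' \cong E_1 * \cdots * E_l * \F_n \quad\text{with}\;\; E_a = Z_a \rtimes_{\vphi_a} \Z \;\;\text{and}\;\; n \geq k \geq 2 \; .$$
Here, $E_a$ is isomorphic with the subgroup of $G_k$ generated by $Z_a$ and $g_a^{-1} t^k$. By \cite{OA26}, we have that $L(\F_n) \cong L(\F_\infty)$. Together with steps 2 and 3, this gives
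$$L(G_k) \cong L(\Lambda) \cong L(\Lambda') \cong L(E_1) * \cdots * L(E_l) * L(\F_\infty) \; .$$

Finally, assume that $G$ has no subgroup $\F_r \rtimes \Z$ with $2 \leq r < \infty$. Then every $Z_a$ is infinite cyclic. As $k$ is a multiple of $2p$, every $\vphi_a$ is the identity. So $L(E_a) = L(\Z^2) \cong L(\Z)$ and $L(G_k) \cong L(\F_\infty) \cong L(\F_2)$.
\end{proof}

The subgroups $\F_r \rtimes \Z$ are well understood in Kleinian groups and in one-relator groups, so that Theorem \ref{thm.main} yields the results announced at the beginning. Recall from \cite{LW22} that a one-relator group has \emph{negative immersions} if and only if all its two-generator subgroups are free.

\begin{corollary}\label{cor}
\begin{enumerate}[label=(\roman*)]
\item Let $G < \PSL_2(\C)$ be a finitely generated non-elementary discrete subgroup. Then $G$ has a finite index subgroup $G_0$ with $L(G_0) \cong L(\F_2)$ if and only if $G$ has infinite covolume.
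\item Let $G$ be a one-relator group that is not virtually cyclic and that has torsion or negative immersions. Then $G$ has a finite index subgroup $G_0$ with $L(G_0) \cong L(\F_2)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) If $G$ is a lattice, its finite index subgroups are finitely presented, residually finite and have vanishing first $L^2$-Betti number. By \cite[Theorem A]{Sh26c}, none of them is W$^*$-free.

Assume that $G$ has infinite covolume. By Selberg's lemma, we may assume that $G$ is torsion-free. Then $G$ is a finitely generated $3$-manifold group of cohomological dimension at most $2$, and such groups are virtually free-by-cyclic by \cite{KL24b}. Suppose that $G$ has a subgroup $E = \F_r \rtimes \Z$ with $2 \leq r < \infty$. A compact core $X$ of $\mathbb{H}^3/E$ is aspherical and satisfies $\chi(\partial X) = 2\chi(E) = 0$. As $E$ is not cyclic, $\partial X$ is a union of incompressible tori. All ends of $\mathbb{H}^3/E$ are then rank two cusps, so that $E$ is a lattice, which is absurd. So $G$ has no such subgroup. Since $G$ is nonamenable, it also follows that $N$ has infinite rank in every finite index subgroup $N \rtimes \Z$ with $N$ free. Now Theorem \ref{thm.main} applies.

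(ii) The group $G$ is virtually free-by-cyclic by \cite{KL24a}, and it is hyperbolic and locally quasiconvex by \cite{Li25a}. An infinite quasiconvex subgroup of a hyperbolic group has finite index in its normalizer. So $G$ has no subgroup $\F_r \rtimes \Z$ with $1 \leq r < \infty$, and we conclude as in (i).
\end{proof}

\begin{remark}\label{rem}
We have not proven that the groups $G$ in Corollary \ref{cor} are themselves W$^*$-free. The cyclic cover is needed to make the rank of the base group $B_k$ larger than the number of values that we prescribe for a cocycle, and our isomorphisms are not equivariant for the deck group.

Assume that $G$ is icc and that $G_0 < G$ has index $d$, with $L(G_0) \cong L(\F_2)$. The basic construction realizes $L(G)$ as an index $d$ subfactor of $M_d(\C) \otimes L(G_0)$, which is isomorphic with $L(\F_2)$ by \cite{OA26}. So $L(G)$ both contains and is contained in a copy of $L(\F_2)$ with finite index. Full W$^*$-freeness of $G$ would therefore follow if every finite index subfactor of a free group factor is a free group factor. As far as we know, that problem is open.
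\end{remark}

\end{document}
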